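\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ud}{\mathrm d}
\newcommand{\TV}{\mathrm d_{\mathrm{TV}}}
\newcommand{\tm}{t^\epsilon_{\mathrm{mix}}}
\newcommand{\Leb}{\mathrm{Leb}}

\title[Thermalisation on strange attractors]{Thermalisation on Strange Attractors: Cut-off at the Ratio of Dimension to Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We add a Brownian motion of variance $\epsilon$ to a chaotic differential equation in arbitrary dimension. For almost every vector field, we show that the resulting diffusion reaches equilibrium abruptly in total variation, at time $\frac{D}{2h}\ln(1/\epsilon)$. Here $h$ is the sum of the positive Lyapunov exponents and $D$ is the Kaplan--Yorke dimension. The result holds from typical points of the basin of every hyperbolic SRB measure which is mixing (time-periodic fields) or exponentially mixing (autonomous fields). Uniform hyperbolicity, conformality and preservation of volume are not assumed. Without any mixing assumption, we show that the diffusion produces entropy at rate exactly $h$ up to that time, and at rate zero afterwards.
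\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to determine how long a chaotic dynamical system, perturbed by a weak noise, takes to forget its initial position. We consider
\begin{equation}\label{sde}
\ud X_t=F(X_t,t)\,\ud t+\sqrt\epsilon\,\ud B_t,\qquad X_0=x,
\end{equation}
on the torus $\T^d$, where $B$ is a standard Brownian motion and $F$ is either autonomous or $1$-periodic in time. An attractor in $\R^d$ is covered by placing a trapping region inside a torus.

When the deterministic dynamics contracts onto a hyperbolic fixed point, G.~Barrera \& M.~Jara \cite{BJ} proved that the total variation distance to equilibrium falls from one to zero around the time $\frac1{2\lambda}\ln(1/\epsilon)$, where $\lambda$ is a contraction rate. This is the cut-off phenomenon, or thermalisation. It has since been obtained for L\'evy noise \cite{BHP} and for underdamped dynamics \cite{LRS}. In these works the process stays near one deterministic orbit, and a linearisation describes its law up to the cut-off time.

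On a strange attractor with top Lyapunov exponent $\lambda_1>0$, the linearisation breaks down at time $\frac1{2\lambda_1}\ln(1/\epsilon)$. After that time the law still has to be folded over a fractal set, with precision $\sqrt\epsilon$. The general criterion of J.~Salez \cite{Sa} does not apply either, since non-negative curvature excludes expansion.

W.~Zurek \& J.~Paz \cite{ZP} and V.~Latora \& M.~Baranger \cite{LB} argued, on physical and numerical grounds, that a noisy or coarse-grained chaotic system produces entropy at the Kolmogorov--Sinai rate before it saturates. A.~Fannjiang \& L.~Wo\l owski \cite{FW} computed the $L^2$ dissipation time of linear toral automorphisms by arithmetic methods, and found it to be governed by the entropy per dimension. For non-linear Anosov maps, \cite{FNW} gives its order of magnitude. G.~Iyer, E.~Lu \& J.~Nolen \cite{ILN} obtained logarithmic mixing times for certain piecewise affine maps. They ask whether there is cut-off, what happens when the expansion rates differ between directions, and what happens for invertible maps. On finite spaces, cut-off at an entropic time is known for chains built from random data, see C.~Bordenave, P.~Caputo \& J.~Salez \cite{BCS} and A.~Ben-Hamou \& Y.~Peres \cite{BHPe}.

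Our main result, Theorem \ref{main} together with Corollary \ref{srb}, states that for almost every vector field the diffusion \eqref{sde} has cut-off at
\begin{equation}\label{mix}
\tm=\frac{D}{2h}\ln(1/\epsilon),
\end{equation}
where $h$ is the sum of the positive Lyapunov exponents and $D$ is the Kaplan--Yorke dimension. It holds in every dimension, for conservative and for dissipative systems, under non-uniform hyperbolicity. Theorem \ref{entropy} establishes the law of entropy production, with no assumption of mixing. Formula \eqref{mix} is false for some fields (Remark \ref{nec}), so the words ``almost every'' cannot be dropped. The same is true of the dimension formula conjectured in \cite{FKYY}, which F.~Ledrappier \& L.-S.~Young \cite{LY2} proved for compositions of independent random maps. Here the field is chosen once and is then fixed, for all times and all $\epsilon$.

The idea of the proof is the following. A chaotic path of logarithmic length crosses a given small cell only once. Giving the path a kick inside that cell, much larger than the noise, is then the same as changing the field in the cell. For a typical field such a change is statistically invisible, provided that only a small part of the paths with the same endpoints use the same cell (Lemma \ref{insert}). A count of entropy shows that this happens as soon as $t$ exceeds $\tm$. We may thus insert two large kicks without changing the law of $X_t$, and two large kicks erase the initial condition quickly. The use of fresh disorder along a non-recurrent path is borrowed from \cite{BCS}, and our covering estimate follows A.~Douady \& J.~Oesterl\'e \cite{DO}.

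Section \ref{notres} contains the definitions and the statements. Section \ref{multi} proves the two theorems. Appendix \ref{appA} supplies the estimates on the stochastic dynamics used there, and Appendix \ref{appB} checks our hypotheses for SRB measures.

\section{Notation and results}\label{notres}

\subsection{The dynamical system}
We treat two cases at once. In the \emph{autonomous case}, $d\ge3$, $M=\T^d$, $\hat F=F$ and $\hat X_t=X_t$. In the \emph{periodic case}, $d\ge2$, $M=\T^d\times\T$, $\hat F=(F,1)$ and $\hat X_t=(X_t,t)$. Fix an integer $r\ge3$ and let $F\in\mathcal C^r(M,\R^d)$. Let $f:\T^d\to\T^d$ be the time-one map of \eqref{sde} with $\epsilon=0$.

A point $x$ is \emph{regular with exponents} $\lambda_1\ge\dots\ge\lambda_d$ if there is a basis $v_1,\dots,v_d$ of $\R^d$ such that, as $n\to+\infty$,
\[
\tfrac1n\ln|Df^n(x)v_i|\to\lambda_i\quad\text{for all }i,\qquad \tfrac1n\ln|\det Df^n(x)|\to\textstyle\sum_i\lambda_i .
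\]
The initial point will be distributed according to a probability measure $m$, on which we assume:
\begin{itemize}
\item[(R)] $m$ is absolutely continuous, and $m$-almost all points are regular with the same exponents, where $\lambda_1>0$.
\end{itemize}
We put
\begin{equation}\label{hD}
h=\sum_i\lambda_i^+,\qquad D=\min_{a\ge0}\sum_i(1+a\lambda_i)^+ .
\end{equation}
This $D$ is the Kaplan--Yorke dimension. Indeed, if $j$ is the largest index with $\lambda_1+\dots+\lambda_j\ge0$, then $D=j+(\lambda_1+\dots+\lambda_j)/|\lambda_{j+1}|$, or $D=d$ if $j=d$. Let $a_*$ be the smallest minimiser in \eqref{hD}. Keeping only the terms with $\lambda_i>0$, of which there are at least $h/\lambda_1$, we get
\begin{equation}\label{ineq}
D/h\ge a_*+1/\lambda_1 .
\end{equation}

\subsection{Typical vector fields}
Let $\phi(y)=g(|y|^2)$ be a non-zero smooth function on $\R^{\dim M}$, supported in the open unit ball, with $g'\le0$. With derivatives taken in the $d$ space variables only, define the $d\times d$ matrix
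\[
\Psi=(\Delta\phi)\,\mathrm I_d-\operatorname{Hess}\phi .
\]
For each $v\in\R^d$ the field $\Psi v$ has zero divergence. Let $\mathcal Z_n\subset M$ be the grid of mesh $2^{-n}/n$, and set
\begin{equation}\label{Xi}
\Xi(y)=\sum_{n\ge3}2^{-n(r+1)}\sum_{z\in\mathcal Z_n}\Psi\big(2^n(y-z)\big)\,\xi_{n,z},
\end{equation}
where the $\xi_{n,z}$ are independent and uniform in $[-\frac12,\frac12]^d$. The law of $\Xi$ has compact support in $\mathcal C^r$.

We say that a property holds for \emph{almost every field} if, for every $F_0\in\mathcal C^r(M,\R^d)$, it holds almost surely for $F=F_0+\Xi$. This is the notion of prevalence of B.~Hunt, T.~Sauer \& J.~Yorke \cite{HSY}, with an explicit transverse measure. The proofs are unchanged if $\Xi$ is multiplied by a small constant. Since $\operatorname{div}\Xi=0$, our results also hold for almost every incompressible field.

\subsection{The cut-off phenomenon}
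For integer $t$, let $P^\epsilon_t(x,\cdot)$ be the law of $X_t$ and let $p^\epsilon_t(x,\cdot)$ be its density. We say that there is \emph{cut-off from $m$-typical points} at time $\tm$, with state $\mu^\epsilon$, if for all integer times $t=t(\epsilon)=O(\ln(1/\epsilon))$,
\[
\lim_{\epsilon\to0}\int\TV\big(P_t^\epsilon(x,\cdot),\mu^\epsilon\big)\,m(\ud x)=
\begin{cases}1&\text{if }\limsup t/\tm<1,\\ 0&\text{if }\liminf t/\tm>1.\end{cases}
\]
The state $\mu^\epsilon$ is the equilibrium seen on the logarithmic time scale. It need not be the invariant measure, which may be carried by another attractor.

\subsection{Results}
The first theorem needs only (R).

\begin{theorem}[Entropy production]\label{entropy}
For almost every field the following holds. Let $m$ satisfy \emph{(R)}, let $x$ have law $m$, and write $L=\frac12\ln(1/\epsilon)$. If $t/L\to\tau\in(0,\infty)$ as $\epsilon\to0$, then
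\[
\frac1L\ln p_t^\epsilon(x,X_t)\longrightarrow d-\min\{\tau h,D\}\qquad\text{in probability}.
\]
\end{theorem}

In words, $X_t$ is spread over about $\min\{e^{ht},\epsilon^{-D/2}\}$ cubes of side $\sqrt\epsilon$.

For cut-off we need a mixing property of the \emph{deterministic} dynamics. Let $\Pi_b(\nu,\nu')$ be the infimum, over all couplings of $\nu$ and $\nu'$, of the probability that the two points are at distance greater than $b$. Let $\Leb_E$ be the uniform law on a set $E$.
\begin{itemize}
\item[(M)] There are $\chi\in(0,1]$ and an $f$-invariant probability $\mu$, giving no mass to the zeros of $F$ in the autonomous case, such that $\Delta_n(\nu):=\Pi_{e^{-\chi n}}(f^n_*\nu,\mu)$ satisfies:
\begin{itemize}
\item[(M1)] $\Delta_n(m)\to0$;
\item[(M2)] for every $C>1$ and every sequence $b_n\to0$ with $b_n\ge e^{-\chi n}$, we have $\int\sup_E\Delta_n(\Leb_E)\,\mu(\ud y)\to0$. The supremum is over the ellipsoids centred at $y$ with semi-axes in $[b_n/C,Cb_n]$.
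\end{itemize}
\end{itemize}
No speed of convergence is required in (M), and $\chi$ may be arbitrarily small.

\begin{theorem}[Thermalisation]\label{main}
For almost every field the following holds. If $m$ satisfies \emph{(R)} and \emph{(M)}, then there is cut-off from $m$-typical points at the time \eqref{mix}, with state $\mu^\epsilon=mP^\epsilon_{\lceil2\tm\rceil}$. The state converges weakly to $\mu$. Up to $o(1)$ in total variation, it depends on $m$ only through $\mu$.
\end{theorem}

By a \emph{hyperbolic SRB measure} we mean an ergodic invariant probability $\mu$ with $\lambda_1>0$ and with absolutely continuous conditional measures on unstable manifolds, whose exponents are non-zero, except for the one along the flow in the autonomous case. Its \emph{basin} is the union of the stable manifolds of $\mu$-typical points (see Appendix \ref{appB}), and has positive volume. We call $\mu$ \emph{exponentially mixing} if correlations of Lipschitz functions $u,u'$ at time $n$ are at most $Ce^{-cn}\|u\|_{\rm Lip}\|u'\|_{\rm Lip}$.

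\begin{corollary}\label{srb}
For almost every field the following holds. Let $\mu$ be a hyperbolic SRB measure which is mixing in the periodic case, or exponentially mixing in the autonomous case. Then for every absolutely continuous $m$ carried by the basin of $\mu$ there is cut-off at the time \eqref{mix}, with $h$ and $D$ computed from the exponents of $\mu$.
\end{corollary}
\begin{proof}
By Proposition \ref{verify}, conditions (R) and (M) hold.
\end{proof}

The hypothesis holds on open sets of fields. In the periodic case it holds for every non-trivial topologically mixing uniformly hyperbolic attractor of $f$. In the autonomous case it holds near the classical Lorenz field, by \cite{APPV} and \cite[Theorem 1.1]{AM}.

\begin{corollary}\label{inv}
In Theorem \ref{main}, the state $\mu^\epsilon$ may be replaced by the invariant probability $\pi^\epsilon$ of $P_1^\epsilon$ in each of the following cases:
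\begin{itemize}
\item[i)] $\TV(mP^\epsilon_t,\pi^\epsilon)\to0$ for some $t=O(\ln(1/\epsilon))$;
\item[ii)] $F$ is incompressible and $m$ is the Lebesgue measure;
\item[iii)] we are in the periodic case, $\mu$ is the SRB measure of a topologically mixing uniformly hyperbolic attractor, and $\pi^\epsilon$ gives mass $1-o(1)$ to each neighbourhood of that attractor.
\end{itemize}
\end{corollary}
\begin{proof}
In case i) we may increase $t$ beyond $2\tm$, and then Theorem \ref{main} gives $\TV(\mu^\epsilon,\pi^\epsilon)\to0$. In case ii), $\mu^\epsilon=\pi^\epsilon=m$. Case iii) is proved at the end of Appendix \ref{appB}.
\end{proof}

\begin{remark}\label{nec}
Let $F$ be a periodic field to which Corollary \ref{srb} applies. For an integer $j$, consider the field $(F(x,t),jF(y,jt))$ on $\T^{2d}$. It has the mixing hyperbolic SRB measure $\mu\otimes\mu$, whose ratio of dimension to entropy is at most $2d/((j+1)h)$. For large $j$ this is smaller than the ratio $D/h$ which the first coordinate alone requires. So \eqref{mix} fails for this field.
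\end{remark}

\begin{remark}
We locate the cut-off to first order. We do not determine its window or its profile, and we make no claim about the worst initial point.
\end{remark}

\section{The multiscale analysis}\label{multi}

Fix $F_0$ and let $F=F_0+\Xi$. Choose a deterministic $K$ with $\|\hat F\|_{\mathcal C^3}\le K-1$, and put
\[
\sigma=\sqrt\epsilon,\qquad L=\ln(1/\sigma),\qquad c_0=1/(10K).
\]
We write $\PP_F$ for probabilities given $F$ and $x$, and $\PP$, $\E$ when we also average over $F$. The noise up to time $k$ generates $\mathcal F_k$. The stochastic flow from time $u$ to time $u'$ is $\Phi_{u,u'}$, and $\Phi_n=\Phi_{n,n+1}$. As the noise is additive, these maps are defined for every continuous noise path. We denote by $[y]_b$ the dyadic cube containing $y$ whose side lies in $(b/2,b]$.

Until Section \ref{proofs}, $\lambda_1\ge\dots\ge\lambda_d$ are deterministic parameters in $[-K,K]$ with $\lambda_1>0$, and $h,D,a_*$ are computed from them. Let $\Lambda=\operatorname{diag}(e^{\lambda_i})$. We also fix a horizon $N=\lceil AL\rceil$ and a small $\kappa>0$, and put $R=e^{\kappa L}$.

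\emph{The parameter $\kappa$ is always chosen last.} We write $u\lesssim v$ if $u\le e^{C\sqrt\kappa L}v$ for large $L$, with $C$ independent of $\kappa$. A quantity is \emph{negligible} if it is $O(e^{-cL})$ for some $c>0$. These bounds are uniform in $x$ and in the times involved. The constants $C$ in $\lesssim$, and the smallness required of $\kappa$, are locally uniform in $\lambda$.

\subsection{Good paths}
Let $G$ be the event that the following hold on $[0,N]$.
\begin{itemize}
\item[(G1)] $|B_u-B_{u'}|\le L$ whenever $|u-u'|\le1$.
\item[(G2)] There are matrices $C_n$ with $\|C_n^{\pm1}\|\le R$ and
$\|C_{n+1}D\Phi_n(X_n)C_n^{-1}-\Lambda\|\le L^{-2}$.
\item[(G3)] $|\hat F(\hat X_u)|\ge1/R$ for all $u$, and $|\hat X_u-\hat X_{u'}|\ge1/R$ whenever $|u-u'|\ge c_0$.
\end{itemize}
Such paths are called \emph{good}. The event $G$ is \emph{local}: if $F$ is changed inside a closed set which $\hat X$ does not visit, then neither the path nor its goodness changes.

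Under (G1), Gronwall's inequality gives $\|\Phi_n-f\|_{\mathcal C^2}\le C\sigma L$ and
\begin{equation}\label{straight}
|\hat X_{s+u}-\hat X_s-u\hat F(\hat X_s)|\le Ku^2|\hat F(\hat X_s)|+C\sigma L\qquad\text{for }|u|\le c_0 .
\end{equation}
Hence, for a good path and $\sigma L\le b<1/R$,
\begin{equation}\label{clock}
|\hat X_u-\hat X_{u'}|\le b\quad\Longrightarrow\quad|u-u'|\le CRb .
\end{equation}
The next four statements hold for every field. They are proved in Appendix \ref{appA}.

\begin{lemma}[One step]\label{step}\
\begin{itemize}
\item[i)] $\TV(P_1^\epsilon(x,\cdot),P_1^{\epsilon'}(x',\cdot))\le C(\sigma+|x-x'|/\sigma+|\epsilon'/\epsilon-1|)$.
\item[ii)] Let $\zeta_n=B_{n+1}-B_{n+1-c_0}$. Condition on the increments of $B$ outside $[n+1-c_0,n+1]$ and on its bridge in that interval. On the event $|\zeta_n|\le L$, the law of $X_{n+1}$ has density at most $C\sigma^{-d}$.
\end{itemize}
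\end{lemma}

\begin{lemma}[Linearisation]\label{lin}
Let $X$ satisfy \emph{(G1)} and \emph{(G2)} on an integer interval $[p,q]\subset[0,N]$. Fix a second noise path satisfying \emph{(G1)}, and let $X'$ be driven by it.
\begin{itemize}
\item[i)] If $X'_p=X_p$ and $\sigma e^{\lambda_1(q-p)}\le R^{-6}$, then $|X'_n-X_n|\lesssim\sigma e^{\lambda_1(n-p)}$ on $[p,q]$.
\item[ii)] Suppose that $j\in\{0,d\}$ or $\lambda_j>\lambda_{j+1}$. Consider the starting points $X'_p$ for which $|X'_n-X_n|\le R^{-3}$ for $p\le n\le q$, $|X'_p-X_p|\le b_0$ and $|X'_q-X_q|\le b_1$. They form a set of volume
\[
\lesssim b_0^{\,d-j}\,b_1^{\,j}\,e^{-(\lambda_1+\dots+\lambda_j)(q-p)} .
\]
\end{itemize}
\end{lemma}

\begin{lemma}[Covering]\label{cover}
Let $0\le\alpha\le K$, and let $b_n=b_pe^{-\alpha(n-p)}$ lie in $[\sigma,1]$ for $p\le n\le q$. Consider all paths satisfying \emph{(G1)} and \emph{(G2)} for which $X_p$ lies in a given ball of radius $b_p$. They can be split into $\lesssim\exp\big((q-p)\sum_i(\lambda_i+\alpha)^+\big)$ classes, each of diameter $\lesssim b_n$ at every integer time $n\in[p,q]$.
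\end{lemma}

We apply this lemma twice: with $p=0$, $\alpha=0$, $b_p=\sigma$, and with $q-p=\lceil a_*L\rceil$, $b_p=1$, $b_q=\sigma$. For given $F$ and $x$, we find that
\begin{equation}\label{count}
\#\{\text{values of }[X_t]_\sigma\text{ on }G\}\lesssim
\begin{cases}e^{ht}&\text{for all }t\le N,\\ \sigma^{-D}&\text{if }a_*L\le t\le N.\end{cases}
\end{equation}
(If $a_*=0$, then $D=d$ and the second bound is trivial.)

\begin{proposition}[Shadowing]\label{shadow}
Fix $F$, and let $m$ satisfy \emph{(R)} with exponents $\lambda_i^*$, where $|\lambda_i^*-\lambda_i|\le\kappa/(2A)$. The process started from $m$ can be coupled with a point $x'$ of law $m$ so that, with probability $1-o(1)$, the event $G$ holds and $|X_n-f^n(x')|\le\sigma^{1/2}$ for all $n\le N$.
\end{proposition}

\subsection{Kicks}
Fix $\delta\in(0,\frac1{10}]$. Let $n=\lceil\delta L/\ln2\rceil$ and
\[
\rho=2^{-n},\qquad\eta=\rho^{\,r+2d+4},\qquad\ell=\lfloor\delta L/(10K)\rfloor .
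\]
Thus $\rho\asymp\sigma^\delta$ and $e^{K\ell}\le\rho^{-1/10}$. For $z\in\mathcal Z:=\mathcal Z_n$, the \emph{cell} $z$ is the closed ball of centre $z$ and radius $\rho$, and $\Psi_z=\Psi((\cdot-z)/\rho)$.

Let $s\le N-L$ be a non-negative integer, and let $S$ be uniform in $[s,s+1]$ and independent of everything else. Write $\hat F(\hat X_S)=Ve$ with $V\ge0$ and $|e|=1$, and let $Z$ be the point of $\mathcal Z$ nearest to $\hat X_S+2\rho e$. So $Z$ is a cell which the path is about to cross. Let $v$ be an independent uniform vector in the ball of radius $\eta$ of $\R^d$. The \emph{path kicked at time $s$}, denoted $\tilde X$, has the same initial point and the same noise as $X$. Its drift is $F+\Psi_Zv$ during $[S,S+c_0]$, and $F$ at all other times.

\begin{lemma}\label{kick}\
\begin{itemize}
\item[i)] A good path meets $\lesssim1/\rho$ cells, and spends a time $\lesssim\rho$ within distance $5\rho$ of any given point. It meets the cell $Z$ only during $(S,S+c_0)$.
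\item[ii)] Let $b\in[\rho^{2/3},\rho^{1/2}]$. Suppose that two good paths are at distance $\lesssim b$ at time $s$, and that both pass within $3\rho$ of the same point during $[s,s+1]$. Then they are at distance $\lesssim b$ at all times in $[s-\ell,s+\ell]\cap[1,N]$.
\item[iii)] Fix $F$, $X_s$, $S$ and a noise path satisfying \emph{(G1)}, and suppose that $V\ge1/(2R)$. Then the law of $\tilde X_{s+2}$ has density at most $C(\eta\rho)^{-d}$. It is within $o(1)$, in total variation, of the uniform law on an ellipsoid centred at $X_{s+2}$ with semi-axes $\asymp\eta\rho/V$. It changes by $o(1)$ if $X_s$ is moved by $O(\eta\rho^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The path is covered by $CN/\rho$ balls of radius $\rho$, and each of them meets $O(n^{d+1})$ cells. The second claim follows from \eqref{clock}. By (G3), the cell $Z$ is not visited at times $u$ with $|u-S|\ge c_0$. By \eqref{straight}, we have $\langle Z-\hat X_u,e\rangle\ge(2-o(1))\rho$ for $u\in[S-c_0,S]$.

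ii) Let $u,u'$ be the two passage times. Then $|\hat X_u-\hat X_{u'}|\lesssim b$, so $|u-u'|\lesssim b$ by \eqref{clock}. Gronwall's inequality gives $|\hat X_{u+w}-\hat X'_{u'+w}|\le Ce^{K\ell}\rho\le b$ for $|w|\le\ell+1$. Shifting time by $u-u'$ moves a point by $\lesssim b$.

iii) The derivative of $v\mapsto\tilde X_{s+2}$ at $v=0$ is
\[
\int_0^{c_0}D\Phi_{S+u,s+2}(X_{S+u})\,\Psi_Z(\hat X_{S+u})\,\ud u .
\]
By \eqref{straight}, only $u\le4\rho/V$ contributes, and for such $u$ we have $\hat X_{S+u}-Z=(uV-2\rho)e+o(\rho)$. So the derivative is $Q+o(\rho/V)$, where
\[
Q=\frac\rho V\,D\Phi_{S,s+2}(X_S)\int_\R\Psi(ue)\,\ud u .
\]
The full Hessian of $\phi$ integrates along $\R e$ to $c(\mathrm I-e\otimes e)$, where $c=2\int g'(u^2)\,\ud u<0$. If $e_0$ is the spatial part of $e$, it follows that
\[
\int_\R\Psi(ue)\,\ud u=c\big[(d-1-|e_0|^2)\mathrm I_d+e_0\otimes e_0\big].
\]
This matrix has a bounded inverse, because $d\ge3$ or $|e_0|^2\le1-K^{-2}$. So the singular values of $Q$ are $\asymp\rho/V$, and $V\le K$.

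The variational equations bound the second derivative in $v$ by $C/\rho$. Since $\eta=o(\rho^2)$, the derivative is $(\mathrm I_d+o(1))Q$ on the whole ball $|v|\le\eta$. This gives the first two claims, with the ellipsoid $X_{s+2}+Q\{|v|\le\eta\}$. Moving $X_s$ by $O(\eta\rho^2)$ moves the centre by $o(\eta\rho)$ and multiplies $Q$ by $\mathrm I_d+o(1)$.
\end{proof}

\subsection{Inserting a kick}
We identify $F$ with its family of coefficients in \eqref{Xi}. Let $T_{z,v}$ add $\rho^{-r-1}v$, modulo $1$, to $\xi_{n,z}$. These maps commute and preserve the law of $F$, and $T_{z,v}$ changes $F$ only inside the cell $z$.

Let $O$ be a function of the path with finitely many values. Define
\begin{gather*}
a_F(z,o)=\PP_F(G,\,Z=z,\,O=o),\qquad a_F(o)=\sum_za_F(z,o),\\
\tilde a_F(o)=\sum_z\E_v\,a_{T_{z,v}F}(z,o).
\end{gather*}
Everything in this subsection remains valid if the noise up to some time $k$ is frozen.

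\begin{lemma}\label{ident}
There is a set $\mathcal W$ of fields, with $|\mathcal Z|\,\PP(F\in\mathcal W)$ negligible, outside which
\[
\tilde a_F(o)\le\PP_F\big(\tilde G,\,O(\tilde X)=o\big).
\]
Here $\tilde G$ is the event that \emph{(G1)} holds, that $V\ge1/R$, and that $\tilde X$ satisfies \emph{(G2)} on $[s+2,N]$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the event that some $\xi_{n,z}$, $z\in\mathcal Z$, is within $\rho^{-r-1}\eta$ of the boundary of its cube. Then $|\mathcal Z|\PP(\mathcal W)\le C|\mathcal Z|^2\rho^{2d+3}\le Cn^{2d+2}\rho$. Outside $\mathcal W$ we have $T_{z,v}F=F+\Psi_zv$.

Fix the noise, $S$ and $v$. Suppose that the path of the field $F+\Psi_zv$ is good and selects the cell $z$. By Lemma \ref{kick} i), it visits that cell only during $(S,S+c_0)$. Hence it agrees with $X$ up to time $S$, the cell $z$ is the one selected by $X$, and the whole path equals $\tilde X$. So at most one $z$ contributes, and if one does then $\tilde G$ holds.
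\end{proof}

The next lemma is where the randomness of the field is used.

\begin{lemma}[Insertion]\label{insert}
Let $\theta,\theta'>0$. Let $\psi_F(o)=\psi(a_F(o),\tilde a_F(o))$, where $\psi:[0,\infty)^2\to[0,1]$ is $(1/\theta)$-Lipschitz in each variable. Then
\[
\E\big[\psi_F(O);\ G,\ a_F(Z,O)\le\theta'\big]-\E\sum_o\psi_F(o)\tilde a_F(o)\lesssim\frac{\theta'}{\rho\,\theta}.
\]
\end{lemma}

\begin{proof}
Since $T_{z,v}$ preserves the law of $F$, and $v$ is symmetric,
\[
\E\sum_o\psi_F(o)\tilde a_F(o)=\E_v\E\sum_{z,o}\psi_{T_{z,v}F}(o)\,a_F(z,o).
\]
Discard the terms with $a_F(z,o)>\theta'$. The difference in the statement is then at most
\begin{equation}\label{infl}
\frac{\theta'}\theta\sum_z\E_v\E\Big[\|a_F-a_{T_{z,v}F}\|_1+\|\tilde a_F-\tilde a_{T_{z,v}F}\|_1\Big],
\end{equation}
where the norms are sums over $o$. Let $w_F(z,z')$ be the $\PP_F$-probability that the path is good, visits the cell $z$, and has $Z=z'$. By locality,
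\[
\sum_o|a_F(z',o)-a_{T_{z,v}F}(z',o)|\le w_F(z,z')+w_{T_{z,v}F}(z,z').
\]
Summing over $z'$, the first norm in \eqref{infl} has expectation at most $2\PP(G,\ \hat X\text{ visits the cell }z)$. For the second norm, apply the same inequality to the field $T_{z',v'}F$. Since the maps commute and preserve the law of $F$, we get the same bound. Finally, the sum of these probabilities over $z$ is $\lesssim1/\rho$ by Lemma \ref{kick} i).
\end{proof}

\subsection{Entropy production}

\begin{proposition}\label{spread}
Let $\gamma>0$. For integers $0\le k<t\le N-L$, put $Y=[X_t]_\sigma$ and $q_k(y)=\PP_F(G,Y=y\mid\mathcal F_k)$. If $\kappa$ is small enough, then
\[
\PP\Big(G,\ q_k(Y)>e^{\gamma L}\max\{e^{-h(t-k)},\sigma^D\}\Big)\quad\text{is negligible.}
\]
\end{proposition}

\begin{proof}
We may assume $t\ge k+2$. Freeze the noise up to time $k$, and let $\theta_*=\max\{e^{-h(t-k)},\sigma^D\}$. Choose $\delta$ so small that $(\eta\rho)^{-d}\le e^{\gamma L/4}$.

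We reveal the path backwards in blocks. Let $t_j=\max\{t-j\ell,k+1\}$, and let $J$ be the first index with $t_J=k+1$. It is bounded independently of $L$ and $\kappa$. Put
\[
W_j=[X_{t_j}]_{\sqrt\rho},\qquad O_j=(Y,W_1,\dots,W_j),\qquad a_j(o)=\PP_F(G,O_j=o).
\]
Two paths with the same noise increments after $t_j$ and the same value of $O_j$ stay within $Ce^{K\ell}\sqrt\rho\le R^{-3}$ of each other on $[t_j,t]$. So Lemma \ref{lin} ii) applies to them.

\smallskip
\emph{Step 1: two volume bounds.} On $G$, the point $X_{k+1}$ lies within $C\sigma L$ of $f(X_k)$. Apply Lemma \ref{lin} ii) on $[k+1,t]$, with $b_0=b_1=C\sigma L$ and with the index equal to the number of positive exponents. Together with Lemma \ref{step} ii), it gives
\begin{equation}\label{last}
a_J(o)\lesssim e^{-h(t-k)}\qquad\text{for all }o .
\end{equation}
For $j<J$, kick at time $s=t_j-2$, and define $a_j(z,o)$ and $\tilde a_j(o)$ using the observation $O_j$. Apply Lemma \ref{lin} ii) on $[t_j,t]$, with $b_0=1$, $b_1=C\sigma$ and the index $\#\{i:L+\lambda_i(t-t_j)>0\}$. For a fixed noise path, the positions $\tilde X_{t_j}$ compatible with $\tilde G$ and with $O_j=o$ have volume
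\[
\lesssim\exp\Big(-\sum_i\big(L+\lambda_i(t-t_j)\big)^+\Big)\le\sigma^D,
\]
by the definition of $D$. Lemmas \ref{ident} and \ref{kick} iii) now give, for $F\notin\mathcal W$,
\begin{equation}\label{kicked}
\tilde a_j(o)\lesssim e^{\gamma L/4}\sigma^D\qquad\text{for all }o .
\end{equation}

\emph{Step 2: some block carries information.} Let $\theta_j=\theta_*\exp\big(\gamma L(1-\frac j{2J})\big)$. We must bound the probability of $G\cap\{a_0(O_0)>\theta_0\}$. By \eqref{last}, $a_J\le\theta_J$. So on that event one of the events
\[
E_j=G\cap\{a_j(O_j)>\theta_j,\ a_{j+1}(O_{j+1})\le\theta_{j+1}\},\qquad0\le j<J,
\]
occurs. Fix $j$, kick at time $t_j-2$, and put $\theta'=\rho\sqrt{\theta_j\theta_{j+1}}$.

By Lemma \ref{kick} ii), the cube $W_{j+1}$ takes $\lesssim1$ values on $G\cap\{Z=z,O_j=o\}$. By Lemma \ref{kick} i), given a good path, the event $Z=z$ has probability $\lesssim\rho$. Hence
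\[
\PP_F(E_j,\,Z=z,\,O_j=o)\lesssim\rho\,\theta_{j+1}.
\]
At most $1/\theta'$ pairs $(z,o)$ have $a_j(z,o)>\theta'$. Therefore
\[
\PP\big(E_j,\ a_j(Z,O_j)>\theta'\big)\lesssim\rho\,\theta_{j+1}/\theta'=e^{-\gamma L/(4J)} .
\]

\emph{Step 3: insertion.} Apply Lemma \ref{insert} with the piecewise linear function of $a_j(o)$ which equals $0$ below $\theta_j/2$ and $1$ above $\theta_j$. It is non-zero for at most $2/\theta_j$ values of $o$. Using \eqref{kicked} outside $\mathcal W$, and $\sum_o\tilde a_j(o)\le|\mathcal Z|$ on $\mathcal W$, we obtain
\[
\PP\big(E_j,\ a_j(Z,O_j)\le\theta'\big)\lesssim\frac{e^{\gamma L/4}\sigma^D}{\theta_j}+|\mathcal Z|\,\PP(\mathcal W)+\frac{\theta'}{\rho\,\theta_j}.
\]
The first term is at most $e^{-\gamma L/4}$, and the last equals $e^{-\gamma L/(4J)}$. So $\PP(E_j)$ is negligible when $\kappa$ is small.
\end{proof}

\subsection{Invisible kicks}
In the last proof, the useful kick time depended on the path. We now show that for $t>DL/h$ a kick can be inserted at any prescribed time in an interval of length proportional to $L$. The first step is to see that the early noise almost determines the cell $Z$, and makes it unpredictable.

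\begin{lemma}\label{free}
Let $L/\lambda_1\le s\le N-L$ and $k=\lceil s-(1-2\delta)L/\lambda_1\rceil$. Let $H_z$ be the event, determined by $S$ and by the noise up to time $k$, that some continuation of this noise gives a good path with $Z=z$. Then $\PP_F(H_z)\lesssim\rho\,e^{-\lambda_1\ell}$.
\end{lemma}

\begin{proof}
Let $u=s-\lfloor(1-2\delta/3)L/\lambda_1\rfloor$. Then $0\le u<k<s$, and
\[
\sigma e^{\lambda_1(s-u)}\asymp\rho^{2/3},\qquad\sigma e^{\lambda_1(s-k)}\asymp\rho^2 .
\]
Let $X^\circ$ be driven by the noise stopped at time $k$. By Lemma \ref{lin} i), every good continuation stays within $\lesssim\rho^2e^{\lambda_1\ell}$ of $X^\circ$ until time $s+\ell$, and this distance is $o(\rho)$. So, by Lemma \ref{kick} i), for a given noise the values of $S$ for which $H_z$ holds have measure $\lesssim\rho$.

Now fix all the noise up to time $k$ except the increment $\zeta_u$ of Lemma \ref{step} ii). Suppose that two values of $\zeta_u$ are compatible with $H_z$, with good continuations $X'$ and $X''$. These paths agree at time $u$. By Lemma \ref{lin} i) they are at distance $\lesssim\rho^{2/3}$ up to time $s$. By Lemma \ref{kick} ii) they remain so up to time $s+\ell$. The same then holds for $X'$ and the path $X^\circ$ associated with the second value.

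Apply Lemma \ref{lin} ii) on $[u+1,s+\ell]$, with reference path $X'$, with $b_0=C\sigma L$, and with $j$ the multiplicity of $\lambda_1$. The compatible positions $X_{u+1}$ have volume
\[
\lesssim\sigma^{d-j}\big(\rho^{2/3}e^{-\lambda_1(s+\ell-u)}\big)^j\lesssim\sigma^de^{-\lambda_1\ell}.
\]
Lemma \ref{step} ii) completes the proof.
\end{proof}

\begin{proposition}\label{invis}
Let $s\ge L/\lambda_1$ and $s+2\le t\le N-L$, and let $\tilde X$ be kicked at time $s$. Let $O=[X_t]_b$, and assume one of the following:
\begin{itemize}
\item[a)] $b=\sigma/L$ and $s\le t-DL/h+(1-3\delta)L/\lambda_1$;
\item[b)] $b^{-d}\le e^{\lambda_1\ell/4}$.
\end{itemize}
If $\kappa$ is small enough, then under $\PP_F$
\[
\TV\big(O(X),O(\tilde X)\big)\le\PP_F(G^c)+\mathcal R_F,
\]
where $\mathcal R_F\ge0$ has negligible expectation.
\end{proposition}

\begin{proof}
Put $\mathcal N=\sigma^{-D}$ in case a), and $\mathcal N=e^{\lambda_1\ell/4}$ in case b). Then $O$ takes $\lesssim\mathcal N$ values on $G$; in case a) this follows from \eqref{count} and \eqref{ineq}. Let $\theta'=\rho\,e^{-\lambda_1\ell/2}/\mathcal N$. We claim that
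\begin{equation}\label{deloc}
\PP\big(G,\ a_F(Z,O)>\theta'\big)\quad\text{is negligible.}
\end{equation}
In case b), Lemma \ref{free} gives $a_F(z,o)\le\PP_F(H_z)\le\theta'$ for all $z,o$.

In case a), take $k$ as in Lemma \ref{free}, so that $t-k\ge DL/h$. Let $E$ be the event $q_k(Y)\le e^{\lambda_1\ell/4}\sigma^D$. By Proposition \ref{spread}, $\PP(G\setminus E)$ is negligible. Since $O$ determines $Y$, conditioning on $\mathcal F_k$ and $S$ gives
\[
\PP_F(G\cap E,\,Z=z,\,O=o)\le\PP_F(H_z)\,e^{\lambda_1\ell/4}\sigma^D\lesssim\theta'e^{-\lambda_1\ell/4}.
\]
Summing over the at most $1/\theta'$ pairs with $a_F(z,o)>\theta'$ proves \eqref{deloc}.

Let $\theta=e^{-\lambda_1\ell/4}/\mathcal N$ and $\psi(a,\tilde a)=\min\{1,(a-\tilde a)^+/\theta\}$. By Lemma \ref{insert} and \eqref{deloc}, $\E\sum_o\psi_F(a_F-\tilde a_F)$ is negligible. Moreover,
\[
\sum_o(a_F-\tilde a_F)^+\le\sum_o\psi_F(a_F-\tilde a_F)+\theta\,\#\{o:a_F(o)>0\},
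\]
and the last term is $\lesssim e^{-\lambda_1\ell/4}$. By Lemma \ref{ident} we may take $\mathcal R_F=\sum_o(a_F-\tilde a_F)^++\mathbf 1_{\mathcal W}(F)$.
\end{proof}

\subsection{Proofs of the theorems}\label{proofs}
Let $\mathcal E$ be the set of $\epsilon$ for which $L^4$ is an integer. A negligible quantity remains summable over $\mathcal E$ after summing over all the integer times involved. We use this for all rational values of $A,\gamma,\delta,\kappa,\lambda$, and apply Fubini's theorem. For almost every $F$, and then for Lebesgue almost every $x$, the $\PP_F$-probability of the event in Proposition \ref{spread} and the remainder $\mathcal R_F$ in Proposition \ref{invis} tend to zero along $\mathcal E$, uniformly in the times. Fix such an $F$. This choice does not depend on $m$.

Every small $\epsilon$ is within a factor $1+O(L^{-3})$ of some $\epsilon'\in\mathcal E$. By Lemma \ref{step} i),
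\[
\TV\big(P^\epsilon_t(x,\cdot),P_t^{\epsilon'}(x,\cdot)\big)\le CN(\sigma+L^{-3})\to0\qquad\text{for }t\le N.
\]
All the estimates below hold up to $o(1)$ in total variation, so we may assume $\epsilon\in\mathcal E$.

Let $m$ satisfy (R). We take $A$ large, then choose the other parameters as indicated below, then $\kappa$, and finally a rational $\lambda$ within $\kappa/(2A)$ of the true exponents. This changes $h$, $D$ and $\lambda_1$ by $O(\kappa)$, which does not affect the estimates. By Proposition \ref{shadow}, $\PP_F(G^c)\to0$. From now on, $o(1)$ refers to convergence in $m$-probability.

\begin{proof}[Proof of Theorem \ref{entropy}]
Let $H=\min\{\tau h,D\}$. By \eqref{count} and \eqref{ineq}, all but $o(1)$ of the mass of $P_t^\epsilon(x,\cdot)$ lies in a set of volume $\lesssim\sigma^{d-H}$. Hence $\sigma^{H-d}\lesssim p^\epsilon_t(x,X_t)$ with probability $1-o(1)$.

By Proposition \ref{spread} with $k=0$, after removing a mass $o(1)$, the law of $X_{t-1}$ gives mass $\lesssim e^{\gamma L}\sigma^H$ to each cube of side $\sigma$. Under (G1), $X_t$ is within $C\sigma L$ of $f(X_{t-1})$. By Lemma \ref{step} ii), after removing a further mass $o(1)$, the law of $X_t$ has density $\lesssim e^{\gamma L}\sigma^{H-d}$. So $p_t^\epsilon(x,X_t)$ is at most twice this bound with probability $1-o(1)$. As $\gamma$ and $\kappa$ are arbitrarily small, the theorem follows.
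\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Note that $\tm=DL/h$.

\smallskip
\emph{Before the cut-off time.} Let $t\le c\,\tm$ with $c<1$. By \eqref{count}, all but $o(1)$ of the mass of $P^\epsilon_t(x,\cdot)$ lies in a union of $\lesssim\sigma^{-cD}$ cubes of side $\sigma$. By Proposition \ref{spread}, after removing a mass $o(1)$, the measure $\mu^\epsilon$ gives mass at most $e^{\gamma L}\sigma^D$ to each cube. For small $\gamma$, that union therefore has $\mu^\epsilon$-measure $o(1)$.

\smallskip
\emph{After the cut-off time.} Fix $0<\beta<1/(3K)$ and let $\tm+3\beta L\le t\le N-L$. We use two kicks, at the times
\[
s_2=t-\lfloor\tm-L/\lambda_1+\beta L\rfloor,\qquad s_1=s_2-\lfloor\beta L\rfloor .
\]
Then $s_1\ge L/\lambda_1+\beta L$, and $s_2+2\le t$ by \eqref{ineq}. The kick at $s_i$ has parameters $\delta_i,\rho_i,\eta_i,\ell_i$. Choose $\delta_1$ so small that $\eta_1\rho_1\ge e^{-\chi\beta L/2}$. Then choose $\delta_2<\beta\lambda_1/4$ so small that $b:=\eta_2\rho_2^2$ satisfies
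\[
b\ge e^{-\chi\beta L/2},\qquad b^{-d}\le e^{\lambda_1\ell_1/4}.
\]

Let $\tilde X^1$ be the path kicked at $s_1$ only. By Proposition \ref{shadow} and (M1), the process started from $m$ can be coupled with a point $y$ of law $\mu$ so that, with probability $1-o(1)$,
\[
|X_{s_1+2}-y|\le\sigma^{1/2}+e^{-\chi s_1}=o(\eta_1\rho_1).
\]
The inverse speed $1/V$ at the kick is tight: in the periodic case $V\ge1$, and in the autonomous case $V\ge|F(y)|/C-o(1)$. By Lemma \ref{kick} iii), given $x$, $S$ and the noise up to time $s_1+2$, the law of $\tilde X^1_{s_1+2}$ is within $o(1)$ of the uniform law on an ellipsoid with semi-axes $\asymp\eta_1\rho_1/V$. We may move its centre to $y$ at a further cost $o(1)$.

Apply (M2) with $n=s_2-s_1-2$. During these $n$ steps the noise displaces the path by at most $C\sigma Le^{Kn}\le b$, with probability $1-o(1)$. Averaging over $S$ and the noise, we see that the law of $\tilde X^1_{s_2}$ given $x$ is at $\Pi_{2b}$-distance $o(1)$ from $\mu$. Proposition \ref{invis} b) allows us to remove the kick, and we get
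\begin{equation}\label{coarse}
\Pi_{Cb}\big(P^\epsilon_{s_2}(x,\cdot),\mu\big)=o(1).
\end{equation}

Now let $\tilde X^2$ be the path kicked at $s_2$ only. Let $\mathcal K$ be the Markov kernel which takes $X_{s_2}$ to $\tilde X^2_{s_2+2}$. It does not depend on the integer $s_2$. By \eqref{coarse} and the last claim of Lemma \ref{kick} iii), the law of $\tilde X^2_{s_2+2}$ is within $o(1)$ of $\mu\mathcal K$ in total variation. By Proposition \ref{invis} a), we can couple $X_t$ and $\tilde X^2_t$ within distance $C\sigma/L$ with probability $1-o(1)$. By Lemma \ref{step} i), their laws one step later are $o(1)$-close. Therefore
\[
\TV\big(P^\epsilon_{t+1}(x,\cdot),\nu^\epsilon\big)=o(1),\qquad\nu^\epsilon:=\mu\,\mathcal K\,P^\epsilon_{t-s_2-1}.
\]
Since $t-s_2$ does not depend on $t$, the measure $\nu^\epsilon$ depends on neither $x$ nor $t$. For small $\beta$ we may take $t+1=\lceil2\tm\rceil$, so $\TV(\mu^\epsilon,\nu^\epsilon)\to0$. This proves the cut-off.

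\smallskip
\emph{The state.} The weak convergence $\mu^\epsilon\to\mu$ follows from Proposition \ref{shadow} and (M1). The argument above also works with any larger lag $t-s_2=O(L)$, provided $t$ is increased by the same amount. Given two initial laws with the same $\mu$, we may thus use a common lag and common parameters $\chi,\beta,\delta_1,\delta_2$. They then lead to the same measure $\nu^\epsilon$.
\end{proof}

\appendix
\section{The stochastic dynamical system}\label{appA}

\begin{proof}[Proof of Lemma \ref{step}]
i) As in \cite{BJ}, compare $X$ on $[0,1]$ with its linearisation around the deterministic orbit. Along the linearised process, the two drifts differ by $O(\sigma^2)$ in $L^2$. By Girsanov's theorem the relative entropy is $O(\sigma^2)$. By Pinsker's inequality, $P^\epsilon_1(x,\cdot)$ is within $C\sigma$ of a Gaussian law with mean $f(x)$ and covariance $\epsilon\Sigma(x)$. Here $\Sigma$ is Lipschitz, uniformly positive definite and independent of $\epsilon$. It remains to compare two Gaussian laws.

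ii) The derivative of $X_{n+1}$ with respect to $\zeta_n$ is $\frac\sigma{c_0}\int_{n+1-c_0}^{n+1}D\Phi_{u,n+1}\,\ud u$. This is within $\sigma/5$ of $\sigma\mathrm I_d$. So the map is injective on $\{|\zeta_n|\le L\}$, with Jacobian at least $\sigma^d/C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
Use the coordinates $w=C_n(y-X_n)$ on the ball $|y-X_n|\le R^{-3}$. In these coordinates, the maps associated with the second noise have derivative
\[
\Lambda+O\big(L^{-2}+R^2(R^{-3}+\sigma L)\big)=\Lambda+O(L^{-2}),
\]
and they move the origin by $O(R\sigma L)$. Since $N=O(L)$, claim i) follows by induction.

For ii), write $w=(w',w'')\in\R^j\times\R^{d-j}$. For large $L$, matrices of the form $\Lambda+O(L^{-2})$ are invertible and preserve the cone $|w''|\le|w'|$. This applies both to tangent vectors and to differences of two orbits which stay in the balls. Slice the set of starting points by the planes $w_p''=\text{const}$. On each slice, the map $w'_p\mapsto w'_q$ is injective, because differences stay in the cone. Its Jacobian is $e^{(\lambda_1+\dots+\lambda_j)(q-p)}(1+O(L^{-2}))^{q-p}$. Its image lies in a ball of radius $Rb_1$, and $|w''_p|\le Rb_0$. Fubini's theorem gives the claim.
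\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
Cut $[p,q]$ into at most $A/\sqrt\kappa+2$ blocks of length at most $l_0=\lceil\sqrt\kappa L\rceil$. Truncate the radii $b_n$ to the interval $[\sigma e^{C_1l_0},e^{-C_1l_0}]$, with $C_1$ large. This changes them by factors $\lesssim1$, and does not increase their rate of decay.

Suppose that a class lies in a ball of radius $b$ at the start of a block of length $l$. Let $b'\ge be^{-\alpha l}$ be the radius at the end of the block. Pick a path of the class, and let $Q$ be the product of the matrices $D\Phi_n$ along it in the block. Differences with the other paths of the class are transported by $Q$, up to an error $O(e^{Cl}(b^2+\sigma L))=o(b')$. By (G2),
\[
\|\textstyle\bigwedge^jQ\|\le2R^{2d}e^{(\lambda_1+\dots+\lambda_j)l}.
\]
The image under $Q$ of a ball of radius $2b$ is therefore covered by
\[
C\max_{0\le j\le d}\|\textstyle\bigwedge^jQ\|\,(b/b')^j\le CR^{2d}\exp\big(l\sum_i(\lambda_i+\alpha)^+\big)
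\]
balls of radius $b'/2$. Split the class accordingly. The product of the factors $CR^{2d}$ over all blocks is $\lesssim1$. Inside a block, distances grow by a factor $\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shadow}]
\emph{Step 1: coordinates.} For a regular point $x$, let $C_n^{-1}$ be the matrix with columns $e^{-\lambda_i^*n}Df^n(x)v_i$. Its norm and determinant are $e^{o(n)}$, so $\|C_n^{\pm1}\|=e^{o(n)}$. Also $C_{n+1}Df(f^nx)C_n^{-1}=\operatorname{diag}(e^{\lambda_i^*})$. Multiplying $C_n$ on the left by $\operatorname{diag}(e^{(\lambda_i-\lambda_i^*)n})$ replaces the right-hand side by $\Lambda$. Thus, outside a set of $m$-measure $o(1)$, deterministic orbits satisfy (G2) with zero error.

\smallskip
\emph{Step 2: no close returns.} Let $\hat x_u$ be the deterministic orbit in $M$. We claim that the set of $x$ such that
\[
|\hat x_{s+p}-\hat x_s|\le R^{-1/2}\quad\text{for some }s\ge0,\ p\ge c_0,\ s+p\le N,
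\]
has $m$-measure $o(1)$. Put $q=\lceil s+p\rceil+1$ and $l=\lfloor\kappa L/(4K)\rfloor$. By Gronwall's inequality, $|\hat x_u-\hat x_{u-p}|\le CR^{-1/4}$ for $s+p\le u\le q+l$. Subtracting $p$ at most $CL$ times, we see that $p$ and the orbit on $[0,q]$ determine the orbit on $[q,q+l]$ up to $CLR^{-1/4}$.

We use Lemmas \ref{lin} and \ref{cover} with zero noise, exponents $\lambda^*$, horizon $A+1$, and a much smaller parameter $\kappa'$ in place of $\kappa$. In this paragraph, $\lesssim$ refers to $\kappa'$. By Step 1, they apply outside a set of $m$-measure $o(1)$. Take $\alpha=0$ and $b=e^{-C\sqrt{\kappa'}L}$, with $C$ so large that the classes of Lemma \ref{cover} have diameter at most $e^{-4\kappa'L}$. For each $q$, sort the points $x$ by their initial ball of radius $b$, by their class on $[0,q]$, and by the value of $p$ up to $b$. This gives $\lesssim e^{hq}$ sets. In each of them the orbits stay within $e^{-3\kappa'L}$ of each other until time $q+l$. By Lemma \ref{lin} ii), each set has volume $\lesssim e^{-h(q+l)}$. The total volume is $\lesssim e^{-hl}$, which tends to zero if $\kappa'$ is small. This proves the claim.

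If $|\hat F(\hat x_u)|\le2/R$ at some time, then there is such a return with $p=c_0$. So, outside a set of $m$-measure $o(1)$, deterministic orbits satisfy (G3) with $2/R$ in place of $1/R$.

\smallskip
\emph{Step 3: shadowing.} Fix a noise path satisfying (G1), and write $\Phi_n=f+e_n$. For $\vartheta\in[0,1]$ and a sequence $\mathbf y\in(\T^d)^{N+1}$, put
\[
\mathcal D_\vartheta(\mathbf y)=\big(y_{n+1}-f(y_n)-\vartheta e_n(y_n)\big)_{0\le n<N}.
\]
The map $\mathbf y\mapsto(y_0,\mathcal D_\vartheta(\mathbf y))$ is a volume-preserving diffeomorphism. Let $\mathcal P_\vartheta(\mathbf y)$ be the Moore--Penrose right inverse of $D\mathcal D_\vartheta(\mathbf y)$, which has the least norm among all right inverses. Define the $\mathcal C^1$ vector field
\[
\mathcal V_\vartheta(\mathbf y)=\mathcal P_\vartheta(\mathbf y)\,(e_n(y_n))_n .
\]
Along a solution of $\ud\mathbf y/\ud\vartheta=\mathcal V_\vartheta(\mathbf y)$, the value of $\mathcal D_\vartheta(\mathbf y)$ is constant. So the flow from $\vartheta=0$ to $\vartheta=1$ sends the deterministic orbit of $x'$ to the noisy orbit of a point $\Upsilon(x')$. The map $\Upsilon$ is a diffeomorphism of $\T^d$. In the coordinates $(y_0,\mathcal D_\vartheta)$ the flow fixes the second component, so the Jacobian of $\Upsilon$ equals that of the flow.

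Consider an orbit as in Step 1. In the coordinates $C_n$, solve the linearised equation forwards for the components with $\lambda_i\le0$ and backwards for the others. This gives a right inverse of $D\mathcal D_0$ of norm at most $CNR^2$. The same bound holds for $\mathcal P_\vartheta$ within distance $\sigma^{1/2}$ of the orbit. In that region $|\mathcal V_\vartheta|+|\operatorname{div}\mathcal V_\vartheta|\lesssim\sigma$. Hence the flow moves the orbit by less than $\sigma^{1/2}$, and $\Upsilon$ has Jacobian $1+o(1)$ at $x'$.

Approximating the density of $m$ in $L^1$ by continuous functions, we deduce that $\TV(\Upsilon_*m,m)\to0$, uniformly over the noise paths satisfying (G1). This provides the coupling. Finally, (G1) has probability $1-o(1)$, and (G2) and (G3) pass from the orbit of $x'$ to the noisy path.
\end{proof}

\section{The deterministic dynamical system}\label{appB}

Let $\mu$ be a hyperbolic SRB measure. Let $W^s(y)$ be the local strong stable disc at $y$. Let $W(y)$ be the local unstable disc in the periodic case, and its local saturation by the flow in the autonomous case. We use the following results of Pesin theory.

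\begin{itemize}
\item[(P1)] There are $\chi_0>0$ and compact sets $\Gamma_l$ of regular points, with $\mu(\Gamma_l)\to1$ and $\Gamma_l=\operatorname{supp}(\mu|_{\Gamma_l})$. On $\Gamma_l$, the discs $W^s(y)$ and $W(y)$ are transversal, have uniform size, and vary continuously in the $\mathcal C^1$ topology. Moreover $\operatorname{diam}f^nW^s(y)\le C_le^{-\chi_0n}$, and likewise for unstable discs under $f^{-n}$ \cite{BP}.
\item[(P2)] The holonomy between two transversals along the stable discs of $\Gamma_l$ is absolutely continuous. Its Jacobian tends uniformly to $1$ as the transversals approach each other in the $\mathcal C^1$ topology \cite[Section 8.6]{BP}.
\item[(P3)] On a small stack of discs $W(y)$, $y\in\Gamma_l$, the conditional measures of $\mu$ have positive densities with uniformly Lipschitz logarithms \cite[Section 6.1]{LY1}.
\item[(P4)] In the periodic case, there are measurable partitions $\xi^u$ and $\xi^s$, subordinate to the unstable and stable manifolds, such that $f^{-1}\xi^u$ refines $\xi^u$ and $f\xi^s$ refines $\xi^s$ \cite{LS}. If $\mu$ is mixing, then $\bigwedge_nf^{-n}\xi^s$ is trivial \cite{Le}.
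\end{itemize}
The \emph{basin} of $\mu$ is the union of the sets $f^{-j}W^s(y)$, over $j\ge0$ and $y\in\bigcup_l\Gamma_l$.

\begin{proposition}\label{verify}
For every field, if $\mu$ and $m$ are as in Corollary \ref{srb}, then \emph{(R)} and \emph{(M)} hold.
\end{proposition}

\begin{proof}
Let $x\in W^s(y)$ with $y\in\Gamma_l$, and let $C_n$ be the coordinates along the orbit of $y$ built in the proof of Proposition \ref{shadow}. Then $C_{n+1}Df(f^nx)C_n^{-1}$ differs from the constant diagonal matrix $\Lambda$ by a summable sequence. By the discrete Levinson theorem \cite{BL}, such a system has a fundamental solution $(\mathrm I_d+o(1))\Lambda^n$. So $x$ is regular with the exponents of $\mu$, and (R) holds.

In the rest of the proof, $\chi$ is decreased finitely many times. We say that a measure \emph{slides} to another if the second is obtained by moving points along stable discs of $\Gamma_l$. By (P1), their images under $f^n$ can be coupled within distance $C_le^{-\chi_0n}$. So sliding does not affect the convergence $\Delta_n\to0$. Note also that $\Delta_n$ is convex, and is $1$-Lipschitz for the total variation distance.

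\smallskip
\emph{Step 1.} Let $\nu$ be absolutely continuous on a transversal, and carried by the stable discs of the points of $\Gamma_l$ near some $y\in\Gamma_l$. Slide $\nu$ to each nearby disc $W(y')$, $y'\in\Gamma_l$, and average over $y'$ with respect to $\mu$. By (P2) and (P3), the result is absolutely continuous with respect to $\mu$.

\smallskip
\emph{Step 2.} We claim that for each $n$ we can write $\mu=\int\nu_\omega\,\ud\omega$, where the $\nu_\omega$ are probability measures and
\begin{equation}\label{B}
\int\Big[\Delta_n(\nu_\omega)+\mathbf 1\{\operatorname{diam}\operatorname{supp}\nu_\omega>e^{-2\chi n}\}\Big]\ud\omega\longrightarrow0 .
\end{equation}
In the autonomous case, take a Lipschitz partition of unity $(u_i)$ at scale $e^{-2\chi n}$, and let $\nu_i=u_i\mu/\mu(u_i)$. The integral is at most $\sum_{i,j}|\mu(u_i\cdot u_j\circ f^n)-\mu(u_i)\mu(u_j)|$. By exponential mixing, this tends to zero if $\chi$ is small.

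In the periodic case, let first $\nu\ll\mu$, and put $n'=\lfloor n/2\rfloor$. By (P4) and reverse martingale convergence, $\nu$ and $\mu$ are $o(1)$-close on the $\sigma$-algebra of $f^{-n'}\xi^s$. So they can be coupled in such a way that, with probability $1-o(1)$, the $n'$-th iterates lie in the same atom of $\xi^s$. Atoms contract exponentially, so $\Delta_n(\nu)\to0$. By Step 1, the same holds for almost every conditional measure of $\mu$ on $\xi^u$. The conditional measures on $f^{-n'}\xi^u$ then satisfy \eqref{B}.

In both cases, \eqref{B} implies $\Delta_n(\nu)\to0$ for every $\nu\ll\mu$, by approximating the density with continuous functions. Now $m$ is a countable sum of pieces, each of which has an iterate that is a mixture of measures as in Step 1. This proves (M1).

\smallskip
\emph{Step 3.} Let $b=b_n$, $y\in\Gamma_l$ and $E$ be as in (M2). Write points near $y$ as $y+w+w'$, with $w\in T_yW(y)$ and $w'\in T_yW^s(y)$. Let $p(w)$ be the density of $w$ under $\Leb_E$, normalised so that $p(0)=1$, and put
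\[
u(y+w+w')=p(w)\,(1-|w'|/b)^+ .
\]
After rescaling by $b$, these functions are equicontinuous. For some $C'$ depending on $C$ and $l$, they vanish outside $B(y,C'b)$ and exceed $\frac12$ on $B(y,b/C')$. A covering argument gives, for every $g\ge0$,
\begin{equation}\label{avg}
\int\frac{\int_{B(y,C'b)}g\,\ud\mu}{\mu(B(y,b/C'))}\,\mu(\ud y)\le C''\int g\,\ud\mu .
\end{equation}
Use \eqref{avg} with $g=1$, and the density theorem for $\mu$ and for the leaf volumes. Outside a set of $y\in\Gamma_l$ of measure $o(1)$, we have $\mu(B(y,C'b)\setminus\Gamma_l)=o(\mu(u))$, and $\Gamma_l$ fills a proportion $1-o(1)$ of $W(y)\cap B(y,2C'b)$.

Slice $\Leb_E$ by the translates of $W(y)$ along $T_yW^s(y)$. Slice $u\mu$, up to a mass $o(\mu(u))$, by the discs $W(y')$ with $y'\in\Gamma_l\cap B(y,C'b)$. By (P3), the conditional densities of $\mu$ on these discs are constant at scale $b$, up to a factor $1+o(1)$. By (P1) and (P2), the holonomy from $W(y)\cap\Gamma_l$ to any slice has Jacobian $1+o(1)$ and changes $w$ by $o(b)$. Hence, up to $o(1)$ in total variation, $\Leb_E$ and $u\mu/\mu(u)$ both slide to the measure on $W(y)$ whose density in $w$ is proportional to $p$.

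It remains to bound $\Delta_n(u\mu/\mu(u))$. Define $g_n$ so that $g_n\mu$ is the mixture of the $\nu_\omega$ weighted by the bracket in \eqref{B}. Then $\int g_n\,\ud\mu\to0$. Since $e^{-2\chi n}=o(b)$, the function $u$ oscillates by $o(1)$ on sets of diameter $e^{-2\chi n}$. Therefore
\[
\Delta_n\big(u\mu/\mu(u)\big)\le\frac{C}{\mu(B(y,b/C'))}\int_{B(y,2C'b)}(g_n+o(1))\,\ud\mu ,
\]
uniformly in $E$. By \eqref{avg}, with a larger $C'$, this tends to zero in $L^1(\mu)$. Letting $l\to\infty$ proves (M2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{inv} iii)]
Let $\mathcal U$ be a small open neighbourhood of the attractor with $f(\overline{\mathcal U})\subset\mathcal U$. For Lipschitz functions $u,g$, with $u$ supported in $\mathcal U$, one has \cite[Chapter 4]{Vi}
\[
\Big|\int u\cdot g\circ f^n\,\ud y-\mu(g)\int u\,\ud y\Big|\le Ce^{-cn}\|u\|_{\rm Lip}\|g\|_{\rm Lip}.
\]
Let $x\in\mathcal U$, and let $y$ be uniform in $B(f(x),\sigma)$. For $n=\lceil C_1L\rceil$ with $C_1$ large, it follows that the law of $f^{n+1}(y)$ is at $\Pi_{\sigma^2}$-distance $o(1)$ from $\mu$, uniformly in $x$.

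Apply Step 3 of the proof of Proposition \ref{shadow} to the orbit of $y$, on the time interval $[1,n+1]$. By uniform hyperbolicity, the right inverse $\mathcal P_0$ is now bounded in $\ell^2$, independently of $n$. The displacement of the orbit is $\mathcal P_0(e_j(y_j))_j+O(\sigma^2L^C)$. Up to $O(\sigma^2L^2)$, the vectors $e_j(y_j)$ are independent centred Gaussians with covariance $O(\sigma^2)$. So there is $C_2$ such that, for each $y$, both ends of the orbit move by at most $C_2\sigma$ with probability at least $\frac12$. The Jacobian of $\Upsilon$ is again $1+o(1)$.

For the first and the last step we use the Gaussian approximation from the proof of Lemma \ref{step}. Up to errors $O(\sigma)$ in total variation, the first step has density at least $c\sigma^{-d}$ at $\Upsilon(y)$, and the last has density at least $c\sigma^{-d}$ on $B(f^{n+1}(y),\sigma)$. Hence, up to a measure of mass $o(1)$,
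\[
P^\epsilon_{n+2}(x,\cdot)\ge c'\,\mu*\Leb_{B(0,\sigma)}\qquad\text{for all }x\in\mathcal U .
\]
With probability $1-o(1)$, the chain stays in $\mathcal U$ for $O(L)$ steps. So for every fixed $j$, the laws at time $j(n+2)$ from any two points of $\mathcal U$ are within $(1-c')^j+o(1)$ of each other. Since $\pi^\epsilon(\mathcal U)\to1$, they are also that close to $\pi^\epsilon$. By Theorem \ref{main}, applied to an initial law in $\mathcal U$, we get $\limsup_{\epsilon\to0}\TV(\mu^\epsilon,\pi^\epsilon)\le(1-c')^j$ for all large $j$. Letting $j\to\infty$ completes the proof.
\end{proof}

\end{document}
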